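# The Scott correction in a self-generated magnetic field: a proof by commutator identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Ivrii's asymptotic formula for the ground state energy of heavy molecules in a self-generated magnetic field. It rests on a sum rule and the virial theorem. It uses no microlocal analysis and no information about the minimizing field, and it does not assume the non-magnetic Scott theorem. The result is also stronger: all field-dependent error terms disappear, and the magnetic Scott function equals $1/8$ for small coupling.

## 1. Introduction

Write $x_\pm=\max(\pm x,0)$ and $c_0=2/(15\pi^2)$. For real $A\in\dot H^1(\mathbb R^3)$ put $p=-i\nabla$, $\boldsymbol\pi=p-A$, $B=\nabla\times A$ and
$$P_A=(\sigma\cdot\boldsymbol\pi)^2=\boldsymbol\pi^2-\sigma\cdot B\quad\text{on }L^2(\mathbb R^3;\mathbb C^2).$$
Consider $M$ nuclei with charges $Z_i>0$ at points $y_i$. Let $Z=\sum Z_i$, $V^{\rm nuc}=\sum Z_i|x-y_i|^{-1}$ and $d=\min\{Z^{-1/3},\min_{i\ne j}|y_i-y_j|\}$. The ground state energy of $N$ electrons is
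$$E_N^*=\inf_A\Big\{\inf\operatorname{spec}\Big(\sum_j(P_A-V^{\rm nuc})_j+\sum_{j<l}|x_j-x_l|^{-1}\Big)+\alpha^{-1}\|B\|^2\Big\},$$
where the operator acts on antisymmetric functions. The magnetic Scott function is defined by
$$2S(\kappa)=\lim_{\mu\downarrow0}\Big[\inf_A\Big(\kappa^{-1}\|\nabla A\|^2-\operatorname{Tr}(P_A-|x|^{-1}+\mu)_-\Big)+c_0\int(|x|^{-1}-\mu)_+^{5/2}\Big].$$

**Previous results.** Without a field, the Scott correction is due to Hughes and Siedentop–Weikard for atoms and to Ivrii–Sigal [IS] for molecules. The order $Z^{5/3}$ was reached by Fefferman–Seco and by Ivrii [I2]; see the review [FMS].

With a field, Erdős and Solovej [ES] showed that the leading term is the Thomas–Fermi energy $\mathcal E_N^{\rm TF}$. Erdős, Fournais and Solovej [EFS] found the Scott term with error $o(Z^2)$. The best remainder is given by the main theorem of Ivrii [I1], the first theorem in its section "Main theorems". For $N\asymp Z$, $d\ge1/Z$ and small $\kappa=\alpha Z$, it states that
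$$E_N^*=\mathcal E_N^{\rm TF}+\sum_i2Z_i^2S(\alpha Z_i)+O\big(Z^{3/2}d^{-1/2}+\kappa|\log\kappa|^{1/3}Z^{5/3}d^{-1/3}+Z^{4/3}R_2\big).\tag{1.1}$$
Here $R_2\ge0$ accounts for the magnetic interaction of different nuclei. Whether $S$ really depends on small $\kappa$ is posed as a problem in [I1]. In [EFS] it is conjectured to be strictly decreasing.

**New results.**

**Theorem 1.** Fix $M$ and $c>0$. There are $\kappa_0,C>0$ such that, for large $Z$, $cZ\le N\le Z/c$, $d\ge1/Z$ and $\alpha Z\le\kappa_0$,
$$\Big|E_N^*-\mathcal E_N^{\rm TF}-\tfrac14\sum_iZ_i^2\Big|\le CZ^{3/2}d^{-1/2}.$$
Moreover, $S(\kappa)=1/8$ for $0<\kappa\le\kappa_0$.

Thus (1.1) holds with only its first error term, which is $O(Z^{5/3})$ when $d=Z^{-1/3}$. We do not treat the separate Dirac–Schwinger refinement for very small $\kappa$ in [I1].

Theorem 1 follows from a one-body estimate valid for every field. Let $\ell(x)=\min_i|x-y_i|$.

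**Theorem 2.** Let $0\le Z_i\le Z$ and $1/Z\le d\le\min_{i\ne j}|y_i-y_j|$. Assume $V_+\in L^{5/2}$ and:

- **(V1)** $V\le CZ/\ell$, and $|\nabla^jV|\le CZ\ell^{-1-j}$ for $1\le j\le3$.
- **(V2)** On $|x-y_i|\le d/2$, the function $W_i=V-Z_i/|x-y_i|$ satisfies $|\nabla^jW_i|\le C(Z/d)\ell^{-j}$ for $0\le j\le3$. The same holds for $j=4$ on $|x-y_i|\le c\,dZ_i/Z$.

Then, for all $A\in\dot H^1$,
$$\Big|\operatorname{Tr}(P_A-V)_--c_0\int V_+^{5/2}+\tfrac14\sum_iZ_i^2\Big|\le C'\big(Z^{3/2}d^{-1/2}+Z\|\nabla A\|^2\big).$$

Taking $Z=1$, $V=|x|^{-1}-\mu$ and $d=1/\mu$ gives $S(\kappa)=1/8$ for $\kappa\le1/C'$.

**Method.** The proof in [I1] requires existence and regularity of a minimizing field, microlocal analysis for rough coefficients, long-time propagation estimates, a construction of $S$, and a decoupling of the fields of different nuclei. Two arguments replace these steps.

1. Away from the nuclei, a sum rule and the trapezoid rule give an ordinary differential equation that implies the sharp Weyl law (§3).
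2. Near a nucleus, the virial theorem expresses the energy through the density and the current, both integrated over the nuclear charge (§4). The integrated current is $O(\|\nabla A\|)$ (§5). It is paired with $A$, so the effect of the field is quadratic.

The first argument develops the trace identities of Harrell and Stubbe [HS]; related commutator estimates appear in [CL]. The second is related to Robert's use of dilations in trace formulas [R]. The multiscale localization comes from [IS], and the many-body reduction follows [ES, EFS].

Apart from textbook analysis, we use the Cwikel–Lieb–Rozenblum (CLR) bound, the standard many-body facts recalled in §7, and the Lieb–Loss–Solovej inequality [LLS]:
$$\operatorname{Tr}(P_A-U)_-\le C\int U^{5/2}+C\|B\|^{3/2}\|U\|_{L^4},\qquad U\ge0.\tag{1.2}$$

## 2. Preliminaries

Throughout, $H=P_A-V$ and $\{X,Y\}=XY+YX$. We write $\|\cdot\|$ for the $L^2$ or operator norm and $\|\cdot\|_1$ for the trace norm. A *cutoff at scale $\ell$* is a real function with support of diameter $O(\ell)$ and $|\nabla^j\psi|\le C\ell^{-j}$ for $j\le3$. Auxiliary cutoffs $\chi$ are smooth.

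**Localization.** We define $\operatorname{Tr}(\psi H\psi)_-$ as the supremum of $-\operatorname{Tr}(H\psi\gamma\psi)$ over $0\le\gamma\le1$. If $\sum\theta_i^2=1$ and $\Lambda=\sum|\nabla\theta_i|^2$, then
$$\sum_i\operatorname{Tr}(\theta_i\psi H\psi\theta_i)_-\le\operatorname{Tr}(\psi H\psi)_-\le\sum_i\operatorname{Tr}(\theta_i\psi(H-\Lambda)\psi\theta_i)_-.\tag{2.1}$$
The left inequality uses the trial state $\sum\theta_i\gamma_i\theta_i$, and the right one uses the IMS formula.

For $K=mHm$ with a weight $m>0$ we have $\theta K\theta=\frac12\{\theta^2,K\}+m^2|\nabla\theta|^2$. The trial state $1(K<0)$ then gives
$$0\le\operatorname{Tr}(\theta K_-\theta)-\operatorname{Tr}(\theta K\theta)_-\le\operatorname{Tr}\big(m^2|\nabla\theta|^2\,1(K<0)\big).\tag{2.2}$$

**Weak fields.** Given $k>0$, put $\langle p\rangle=(1+p^2/k^2)^{1/2}$. By Fourier transformation,
$$\|\langle p\rangle^{-s}b\,\langle p\rangle^{s-2}\|_{HS}\le Ck^{3/2}\|b\|_{L^2},\qquad s=0,1,2.\tag{2.3}$$
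In particular, $TT^*$ has density at most $Ck^3\|\langle p\rangle^2\chi T\|^2$ where $\chi=1$.

Call $A$ *$k$-weak* if $\|\nabla A\|^2\le\varepsilon k$, where $\varepsilon$ is a small absolute constant. The letter $D$ stands for any of $p_j$, $A_j$, $k$, possibly times a constant matrix. For a weak field, Sobolev's inequality shows that $D\langle p\rangle^{-1}$ and $\langle p\rangle D\langle p\rangle^{-2}$ have norm $O(k)$, and norm $O(\sqrt\varepsilon\,k)$ if $D=A_j$. Hence
$$\|D\psi\|\le C(\|\sigma\cdot\boldsymbol\pi\,\psi\|+k\|\psi\|),\qquad\|\langle p\rangle^2\psi\|\le C\|(1+P_A/k^2)\psi\|.\tag{2.4}$$

**Matrix elements.** For self-adjoint $K,K'$ we multiply the matrix elements of an operator $Q$ by a kernel $\varkappa(x,y)$, forming $\iint\varkappa(x,y)\,dE_K(x)\,Q\,dE_{K'}(y)$. On Hilbert–Schmidt operators this is the joint functional calculus of left and right multiplication. Pointwise kernel bounds and Cauchy–Schwarz may therefore be used exactly as for matrices. For Lipschitz $\phi$, the divided difference of $\phi$ takes $K'-K$ to $\phi(K')-\phi(K)$, and $[Q,K]$ to $[Q,\phi(K)]$; see [BS].

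**Lemma 3.** Let $A$ be $k$-weak and let $\chi$ be a cutoff at scale $\ell\ge c/k$. On a $c\ell$-neighbourhood of its support, assume $|V|\le Ck^2$, $m\asymp\bar m$ and $|\nabla^jm|\le C_j\bar m\ell^{-j}$. Put $K=mHm$, $\tau=\bar m^2k^2$ and $\langle K\rangle=1+|K|/\tau$.

(a) $\|\langle p\rangle^s\chi\langle K\rangle^{-s/2}\|\le C$ for $s=1,2$.

(b) $\|\langle p\rangle^2\chi\langle K\rangle1(K\le C\tau)\|\le C'$. If $V\le-ck^2$ on the neighbourhood, then $\|\langle p\rangle^2\chi\langle K\rangle1(K\le0)\|\le C(k\ell)^{-2}$.

(c) If $A=0$, $|\nabla V|\le Ck^2/\ell$ and $t\le\tau$, then $1(|K|\le t)$ has density at most $Ck(t/\bar m^2+k/\ell)$ where $\chi=1$.

*Proof.* (a) By (2.4) and IMS,
$$\|\langle p\rangle^2\chi\varphi\|\le C\|\tilde\chi\varphi\|+C\tau^{-1}\|\tilde\chi K\varphi\|\tag{2.5}$$
for a slightly larger cutoff $\tilde\chi$. This is the case $s=2$, and $s=1$ follows by interpolation.

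(b) Suppose $V\le-ck^2$. Cut $(-\infty,0]$ into consecutive intervals $I_0,I_1,\dots$ of length $c'\tau$, with $c'$ small. Test the IMS formula for $\chi K\chi$ on the range of $\Pi=1(K\in I_j)$. This gives
$$(j+1)\|\chi\Pi\|^2\le C(k\ell)^{-2}\|\tilde\chi\Pi\|^2.$$
Iterate ten times, apply (2.5) and sum over $j$. The first assertion follows by applying this to $K+C\tau$ and using (a) on the remaining bounded interval.

(c) We use Morawetz's multiplier. With $s=|x-y|$, integration by parts gives
$$2\operatorname{Re}\langle Hv,(\partial_s+s^{-1})v\rangle=4\pi|v(y)|^2+2\int s^{-1}|\nabla_\perp v|^2+\int\partial_sV\,|v|^2.$$
Take $v=\chi m\varphi/\bar m$, where $\varphi$ is a unit vector in the range of $1(|K|\le t)$. Then $\|\nabla v\|\le Ck$ and $\|Hv\|\le C(t/\bar m^2+k/\ell)$. With Hardy's inequality this bounds $\sup_\varphi|v(y)|^2$, which is comparable to the density. ∎

## 3. The Weyl law from a sum rule

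**Proposition 4.** Let $\psi$ be a cutoff at scale $\ell\ge c/k$, supported in a ball $\mathcal B$ of radius $\ell$. On $2\mathcal B$ assume $V\le Ck^2$ and $|\nabla^jV|\le Ck^2\ell^{-j}$ for $1\le j\le3$. Then, for every $A$,
$$\Big|\operatorname{Tr}(\psi H\psi)_--c_0\int\psi^2V_+^{5/2}\Big|\le Ck^2\ell\Big(k+\int_{2\mathcal B}|\nabla A|^2\Big).$$

We first treat the main case.

**Lemma 5.** On a fixed flat torus let $k\ge c$, $V\asymp k^2$, $\|V\|_{C^3}\le Ck^2$ and $\|A\|_{H^1}^2\le\varepsilon k$. For $\phi$ supported in a fixed coordinate ball,
$$\operatorname{Tr}(\phi H_-)=c_0\int\phi V^{5/2}+O(k^3\|\phi\|_{C^3}).$$

*Proof.* Let $T\in\{k,2k\}$. Let $n(\lambda)$ equal $1$ for $\lambda\le-T$ and $0$ for $\lambda\ge T$, and be linear in between. Put $f=f_T=\int_\lambda^\infty n$ and $g=\int_\lambda^\infty f$. Since $2f_k-f_{2k}\le\lambda_-\le f_k$, it suffices to prove the formula for $f(H)$.

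For $E\ge0$ put $q^2=k^2+E$, and evaluate $n,f,g$ at $H-E$. Let $\lambda_i$ be the eigenvalues of $H-E$, and put $\omega=\lambda_j-\lambda_i$. We use (2.3) and (2.4) with $q$ in place of $k$. In particular, $\Pi=1(H-E\le T)$ has density $O(q^3)$.

*The sum rule.* Let $X$ be real with $\|X\|_{C^3}\le1$, and put $Y=i[H,X]=\{\nabla X,\boldsymbol\pi\}$. Then
$$\sum_j\omega|X_{ij}|^2=(|\nabla X|^2)_{ii},\qquad\sum_j\omega^2|X_{ij}|^2=(Y^2)_{ii}.$$
The trapezoid rule says $|g_i-g_j-\frac\omega2(f_i+f_j)|\le\omega^2|n_i-n_j|$. Multiply by $\omega|X_{ij}|^2$ and sum:
$$\big|2\operatorname{Tr}(|\nabla X|^2g)-\operatorname{Tr}(Y^2f)\big|\le\Sigma:=\sum_{i,j}\frac{n_i-n_j}{\omega}\,|[H,Y]_{ij}|^2.\tag{3.1}$$

*The remainder.* Write $i[H,Y]=F+F'$, where
$$F=4\boldsymbol\pi\cdot(\nabla^2X)\boldsymbol\pi+2\nabla X\cdot\nabla V.$$
Then $F'$ is a sum of terms $bD$ and $Db$ with $\|b\|_{L^2}^2\le Ck$. Here $\nabla B$ and $\Delta^2X$ are written as commutators with $p$.

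The weights in $\Sigma$ are non-negative; they define the Bogoliubov inner product. Cauchy–Schwarz gives
$$\Sigma\le2|\operatorname{Tr}(n[Y,F])|+\sum_{i,j}\frac{n_i-n_j}{\omega}|F'_{ij}|^2.$$
The form $[Y,F]$ is a sum of terms $DcD$ with $c$ bounded, and of terms $bD$ and $Db$ as above. So the first term is $O(q^5+q^4k^{1/2})$. The second is at most $CT^{-1}\|\langle p\rangle^{-1}F'\Pi\|_{HS}^2$, which is $O(T^{-1}q^5k)$ by (2.3). Thus $\Sigma=O(q^5)$.

*The differential equation.* As a form, $Y^2=4\boldsymbol\pi\cdot(\nabla X\otimes\nabla X)\boldsymbol\pi+O(1)$. Polarize (3.1) and use
$$\xi\,I=\sum_l\nabla(\xi x_l)\otimes\nabla x_l-\nabla\xi\otimes\nabla(|x|^2/2),$$
cutting off $x_l$ and $|x|^2$ outside the coordinate ball. For $\xi$ supported in that ball with $\|\xi\|_{C^3}\le1$, this yields
$$3\operatorname{Tr}(\xi g)=2\operatorname{Re}\operatorname{Tr}(\xi\boldsymbol\pi^2f)+O(q^5).$$
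Now $\boldsymbol\pi^2=(H-E)+(V+E)+\sigma\cdot B$ and $|\lambda f+2g|\le CT^2\,1(\lambda\le T)$. For scalar $b$,
$$2i\operatorname{Tr}(b\sigma_3f)=\operatorname{Tr}(b\sigma_1[\sigma_2,f]),\tag{3.2}$$
and similarly under cyclic permutations. Hence $|\operatorname{Tr}(\xi\,\sigma\cdot B\,f)|\le C\|B\Pi\|_{HS}^2\le Cq^4$. We obtain
$$\operatorname{Tr}(\xi(V+E)f)-\tfrac72\operatorname{Tr}(\xi g)=O(q^5\|\xi\|_{C^3}).\tag{3.3}$$

Let $\|\phi\|_{C^3}\le1$ and $G(E)=\operatorname{Tr}(\phi V^{5/2}(V+E)^{-7/2}g)$. Taking $\xi=\phi V^{5/2}(V+E)^{-9/2}$ in (3.3) gives $G'(E)=O(k^5q^{-4})$. So $G(0)=G(\infty)+O(k^3)$.

To find $G(\infty)$, keep $A$ and $V$ fixed. On the relevant spectral subspaces, $H-p^2$ has norm $O(q^{3/2})$. So $g(H-E)-g(p^2-E)$ has Hilbert–Schmidt norm $O(q^5)$ and rank $O(q^3)$, and its trace norm is $o(q^7)$. We may therefore replace $H$ by $p^2$, which gives $G(\infty)=\frac27c_0\int\phi V^{5/2}$. Finally apply (3.3) with $E=0$ and $\xi=\phi/V$. ∎

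*Proof of Proposition 4.* Scale to $\ell=1$. Subtract from $A$ its mean on $2\mathcal B$, which is a gauge transformation, and cut it off outside $\mathcal B$. Two cases are immediate.

(i) If $k\le C$, use (1.2).

(ii) If $V\asymp k^2$ and $\int_{2\mathcal B}|\nabla A|^2\le\varepsilon'k$ with $\varepsilon'$ small, extend the data to a torus and use Lemma 5 and (2.2).

We reduce to these cases by (2.1). A slowly varying length $s(x)$ gives a partition of unity on balls of radii $cs_i=cs(x_i)$ whose doubles have bounded overlap [Hö, §1.4]. On a ball with parameter $k_i\ge c/s_i$, the IMS error changes the Weyl term by $O(k_i^3s_i)$.

(iii) Let $V\asymp k^2$ and $k\ge1$, with $A$ arbitrary. Use the Lipschitz function
$$s(x)=\max\Big(c/k,\ \sup\Big\{s\le c:\int_{|y-x|<s}|\nabla A|^2\,dy\le\varepsilon'k\Big\}\Big).$$
Each small ball falls under (i) or (ii). If $s_i<c$, then $k\le C\int_{|y-x_i|<s_i}|\nabla A|^2$. Also $\sum_is_i\,1(|y-x_i|<s_i)\le C$, by summing over dyadic sizes. So the errors add up to $O(k^3+k^2\int_{2\mathcal B}|\nabla A|^2)$.

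(iv) In general write $V=k^2v$. We may assume $|v|\le C$, since otherwise $V\le0$ on $\mathcal B$. Define $s(x)$ and $w(x)$ by
$$w=s|\nabla v|+s^2=|v|+(ks)^{-2}.$$
On a ball of radius $cs(x)$, both $|v|$ and $s(x)|\nabla v|$ change by only a small multiple of $w(x)$. So $s$ and $w$ vary slowly, and the hypotheses hold on this ball with parameter $k\sqrt w$.

If $(ks)^{-2}\ge cw$, case (i) applies. Otherwise $|v|\asymp w$ on the ball, also after adding the IMS error, so either (iii) applies or the potential is negative. The errors not involving $A$ sum to at most
$$Ck^3\int w^{3/2}s^{-2}\le Ck^3\Big(1+\int\chi|\nabla v|^2|v|^{-1/2}\Big).$$
The last integral equals $-2\int\operatorname{sgn}(v)|v|^{1/2}\operatorname{div}(\chi\nabla v)=O(1)$. ∎

## 4. One nucleus: the virial theorem

In §§4–5 we fix $L\ge1$ and assume:

- $V=|x|^{-1}+W$, with $|\nabla^jW|\le CL^{-1}|x|^{-j}$ for $j\le4$, and $W=-1/L$ for $|x|\ge L$.
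- $A$ is supported in $|x|\le L$, and $\|\nabla A\|^2\le\varepsilon_1L^{-1/2}$ with $\varepsilon_1$ small.

**Proposition 6.** $\operatorname{Tr}H_-=c_0\int V_+^{5/2}-\frac14+O(L^{-1/2})$.

Let $H_z=P_A-z/|x|-W$ and $\bar\gamma=\int_{-\infty}^11(H_z<0)\,dz$. The integrand vanishes for $z\le-C$. The following estimates are proved in §5.

**Lemma 7.** (a) If $|\nabla^jU|\le CL^{-1}|x|^{-j}$ for $j\le3$, then
$$\operatorname{Tr}(U\bar\gamma)=c_0\int U|x|V_+^{5/2}+O(L^{-1/2}).$$
(b) For real vector fields $a$ supported in $|x|\le L$, the current $J(a)=\operatorname{Tr}(\{\sigma\cdot a,\sigma\cdot\boldsymbol\pi\}\bar\gamma)$ satisfies
$$|J(a)|\le C\,\|a/|x|\|\,\|\nabla A\|.$$

*Proof of Proposition 6.* Put $T(z)=\operatorname{Tr}(H_z)_-$, $\Phi=\int_{-\infty}^1T\,dz$, $\dot A=A+(x\cdot\nabla)A$ and $\dot W=2W+x\cdot\nabla W$. The virial theorem gives, for almost every $z$,
$$2T=zT'+\operatorname{Tr}\big[(\dot W+\{\sigma\cdot\dot A,\sigma\cdot\boldsymbol\pi\})\,1(H_z<0)\big].$$
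Its usual proof by difference quotients of dilations applies, because eigenfunctions lie in $H^2\subset L^\infty$ and $\dot A\in L^2$. Integrating in $z$,
$$T(1)=3\Phi-\operatorname{Tr}(\dot W\bar\gamma)-J(\dot A).$$

The classical quantities $T_{\rm cl}=c_0\int V_+^{5/2}$ and $\Phi_{\rm cl}=\frac27c_0\int|x|V_+^{7/2}$ satisfy
$$T_{\rm cl}=3\Phi_{\rm cl}-c_0\int\dot W|x|V_+^{5/2},$$
by integration by parts. Lemma 7 and Hardy's inequality therefore give
$$T(1)-T_{\rm cl}=3(\Phi-\Phi_{\rm cl})+O(L^{-1/2}).\tag{4.1}$$

Now join $(0,-1/L)$ to $(A,W)$ by a line segment. The hypotheses hold uniformly along it. By the Hellmann–Feynman theorem, the derivative of $\Phi$ is $J(A)+\operatorname{Tr}((W+1/L)\bar\gamma)$, with $J$ and $\bar\gamma$ taken at the current point. By Lemma 7, $\Phi-\Phi_{\rm cl}$ changes by $O(L^{-1/2})$. By (4.1), so does $T(1)-T_{\rm cl}$.

At the initial point we have the hydrogen atom, for which
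$$T(1)=2\sum_{n\ge1}n^2\Big(\frac1{4n^2}-\frac1L\Big)_+=\frac{\sqrt L}6-\frac14+O(L^{-1/2}),\qquad T_{\rm cl}=\frac{\sqrt L}6.\qquad∎$$

## 5. Proof of Lemma 7

### 5.1. Reduction to Riesz means

For $\nu>0$ let $m=(|x|^{-1}+\nu)^{-1/2}$ and $K=mHm$, defined as a form. Let $K_0$ be the same operator with $A=0$. We claim that
$$\bar\gamma=\int_0^\infty mK_-m\,d\nu.\tag{5.1}$$
Indeed, $H+s/|x|+s\nu$ has as many negative eigenvalues as $K+s$. Substituting $E=s\nu$ gives
$$\Phi=\int_0^\infty\!\!\int_0^\infty\operatorname{Tr}1(H+s/|x|+E<0)\,dE\,ds=\frac12\int_0^\infty\operatorname{Tr}K_-^2\,d\nu.$$
Differentiating this identity under a rank-one perturbation of $H$ gives (5.1). Convexity justifies differentiation under the integrals.

Let $r,s$ run over $1,2,4,\dots$. Put $\Omega_1=\{|x|\le2\}$ and $\Omega_r=\{r/2\le|x|\le2r\}$ for $r\ge2$. Take a subordinate partition $\sum\theta_r^2=1$. Let $\beta_r^2$ be the integral of $|\nabla A|^2+|A|^2/|x|^2$ over a slight enlargement of $\Omega_r$, so that $\sum\beta_r^2\le C\|\nabla A\|^2$. With $m_r=(r^{-1}+\nu)^{-1/2}$,
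$$\int_0^\infty m_r^2m_s^2\,d\nu\le C\min(r,s)\,(1+|\log(r/s)|).\tag{5.2}$$

For $r\le8L$ and $t>0$ define
$$\Gamma=t/m_r^2,\quad k^2=r^{-1}+\Gamma,\quad n=k(\Gamma+k/r),\quad e_r=m_r^2\,rk\,n^{1/2},\quad t_r=m_r^2r^{-3/2}.$$
Here $k$ is the local momentum and $n$ is the expected density of $\Pi_t=1(|K|\le t)$. The field is $k$-weak, $t_r$ decreases with $r$, and
$$e_r\le Cm_r^2r^{-1/2}(1+t/t_r)^{5/4},\qquad k/(r\Gamma)\le2(t_r/t)^{1/2}\quad\text{for }t\ge t_r.\tag{5.3}$$
From now on $\langle\lambda\rangle=1+|\lambda|/t$ for spectral variables.

Sobolev's inequality gives $H\ge\frac14p^2-C|x|^{-1}1(|x|\le L)$. By CLR, $H$ and $K$ have $O(L^{3/2})$ negative eigenvalues. Also $H-\frac18p^2$ is bounded below by both $-C/|x|$ and $-C$. A convex combination gives
$$H\ge\tfrac18p^2-Cm_1^2m^{-2},\qquad\text{so that }K\ge-Ct_1.\tag{5.4}$$

### 5.2. Density bounds and proof of (a)

Let $\varrho$ be the density of $m\Pi_tm/m_r^2$, restricted to $\Omega_r$.

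*The case $r=1$.* For $\psi=m\varphi/m_1$, (5.4) gives $\|\nabla\psi\|\le Ck\|\langle K\rangle^{1/2}\varphi\|$. If $\varphi=\Pi_t\varphi$ is a unit vector, then $H\psi=(|x|^{-1}+\nu)\,mK\varphi/m_1$. Hence $\||x|\chi H\psi\|\le Ck^2$ and, by Hardy's inequality, $\|\chi H\psi\|\le Ck^3$.

Thus $x\chi\psi$ and $\chi\psi$ have $H^2$ norms $O(k^2)$ and $O(k^3)$ respectively. Since $\|f\|_\infty^2\le C\|\nabla f\|\|\Delta f\|$,
$$\varrho\le Ck^3\min(k,|x|^{-2}).\tag{5.5}$$

*The case $r\ge2$.* Lemma 3 gives $\varrho\le Ck^3$, and $\varrho\le Cn$ for $K_0$. Let $\theta$ be a cutoff near $\Omega_r$ at a scale $\ell\in[c/k,cr]$, and let $|\lambda|\le2t$. Proposition 4, (2.2) and Lemma 3(b) give
$$\operatorname{Tr}(\theta(K-\lambda)_-\theta)=c_0\int\theta^2m^2(V+\lambda m^{-2})_+^{5/2}+O(m_r^2k^3\ell).\tag{5.6}$$
The second difference at $\lambda=0,\pm2t$ yields $\int\theta^2\varrho\le C(k\Gamma\ell^3+k^3\ell/\Gamma)$. If $\Gamma<k/\ell$, first increase $t$ until $\Gamma\asymp k/\ell$. We find that $\varrho$ has mass $O(k\Gamma\ell^3+k^2\ell^2)$ on every ball of radius $\ell$; for $\ell\le c/k$ this follows from $\varrho\le Ck^3$.

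Hence $\varrho*|x|^{-1}\le Cr^2n$. Schur's test for $\varrho^{1/2}p^{-2}\varrho^{1/2}$ gives
$$\int|u|^2\varrho\le Cr^2n\,\|\nabla u\|^2.\tag{5.7}$$

*Proof of Lemma 7(a).* We compare $\operatorname{Tr}(Um^2K_-)$ with $c_0\int Um^4V_+^{5/2}$, noting that $\int_0^\infty m^4d\nu=|x|$.

For $2\le r<2L$, use (5.6) with $\lambda=0$ and $\Gamma=1/r$; by polarization it holds for general $C^3$ test functions. The error from $\Omega_r$ is $O(L^{-1}m_r^4r^{-1/2})$. By (5.4) and (5.5), the same bound holds for $r=1$.

The remaining part of the partition, $\theta^2$, is supported where $V\le0$. There (2.2), applied to $\theta m$, and the CLR bound give the error $O(L^{-1}m_L^4L^{-2}L^{3/2})$. Integrating in $\nu$ and summing over $r$ gives $O(L^{-1/2})$. ∎

### 5.3. A perturbation estimate

For (b), it suffices to take a smooth $a$ supported in one $\Omega_r$, with $\|a/|x|\|=1$, and prove
$$|J(a)|\le C\sum_s\min(r/s,s/r)^{1/5}\beta_s.\tag{5.8}$$
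Schur's test then gives the general case.

We have $K-K_0=\sum_sw_s$, where $w_s=m\theta_s(P_A-p^2)\theta_sm$. For $t\le Ct_1$ and a cutoff $\chi$ near $\Omega_r$,
$$\|am\langle K_0\rangle^{-1}\|_{HS}\le Cm_rr\,n^{1/2},\quad\|D\chi m\langle K\rangle^{-1/2}\|\le Cm_rk,\quad\|w_r\langle K\rangle^{-3/2}\|_{HS}\le C\beta_re_r.\tag{5.9}$$
The last two bounds also hold for $K_0$.

The first bound follows by summing the pointwise density bounds over the windows $\Pi_{2^jt}$. The second is Lemma 3(a), or (5.4) if $r=1$.

For the third, $(P_A-p^2)\theta_r\psi$ is a sum of terms $O(|\nabla A|)\theta_r\psi$ and $D(u\psi)$, with $u=\theta_rA_j$. Use (2.4) and
$$\|\sigma\cdot\boldsymbol\pi(u\psi)\|^2=\operatorname{Re}\langle u^2\psi,P_A\psi\rangle+\|(\nabla u)\psi\|^2.$$
Summing over an orthonormal basis gives, for any $t>0$,
$$\|w_r\Pi_t\|_{HS}^2\le Cm_r^4\int\Big(k^2\frac r{|x|}|\theta_rA|^2+|\nabla A|^2+\frac{|A|^2}{r^2}\Big)\varrho.$$
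For $r\ge2$ this is $O(\beta_r^2e_r^2)$, by (5.7) and $\varrho\le Ck^3$. For $r=1$ it is $O(\beta_1^2m_1^4k^{11/2})$, by (5.5). These bounds grow at most like $t^{11/4}$, so the dyadic sum with weight $\langle K\rangle^{-3}$ converges. This proves (5.9).

Call a Lipschitz function $\phi$ *$t$-admissible* if $|\phi(\lambda)|\le C\langle\lambda\rangle^{-2}$ and $t|\phi'(\lambda)|\le C\langle\lambda\rangle^{-3}$. Its divided difference is then at most
$$Ct^{-1}\langle x\rangle^{-1}\big(\langle x\rangle^{-3/2}+\langle y\rangle^{-3/2}\big)\langle y\rangle^{-1/2}.$$
Write $\phi(K)-\phi(K_0)=\sum_s\delta_s\phi$, where $\delta_s\phi$ is the contribution of $w_s$, with $K_0$ on the left. By (5.9),
$$\|am(\delta_s\phi)m\chi D\|_1\le Ct^{-1}\beta_se_re_s.\tag{5.10}$$

Let $\mathcal C$ be the positively oriented boundary of a left half-disc centred at $0$. Its radius is a large multiple of $t_1$, so that $|\lambda-\zeta|\ge c(|\lambda|+|\zeta|)$ for $\zeta\in\mathcal C$ and $\lambda$ in either spectrum. With $R=(K-\zeta)^{-1}$ and $R_0=(K_0-\zeta)^{-1}$,
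$$K_-=\frac1{6\pi i}\oint_{\mathcal C}\zeta^3R^3\,d\zeta.\tag{5.11}$$
The functions $\phi_j(\lambda)=\zeta^j(\lambda-\zeta)^{-j}$, $j=2,3$, are admissible with $t=|\zeta|$.

Put $q=\max(r,s)$, and call $r,s$ *distant* if $q\ge32\min(r,s)$. For distant $r,s$ and $t\ge t_q$, we claim that (5.10) for $\phi_j$ gains a factor $e^{-\eta}$, where $\eta=c(t/t_q)^{1/2}$.

This is the Combes–Thomas argument. Choose a smooth $h$ equal to $0$ on $\Omega_r$ and $1$ on $\Omega_s$, varying only where $|x|\asymp q$. By Lemma 3(a) and (5.3), conjugation by $e^{\eta h}$ changes $K_0$ by an operator $Q$ with $\|QR_0\|,\|R_0Q\|\le\frac12$. So
$$e^{-\eta h}R_0e^{\eta h}=R_0N_1=N_2R_0,\qquad\|N_1\|,\|N_2\|\le2.$$
Insert this into $\delta_s\phi_j=-\zeta^j\sum_{i=1}^jR_0^iw_sR^{j+1-i}$. Each term acquires the factor $e^{-\eta}$ and is estimated by (5.9) as before.

Using (5.3), we conclude that for distant $r,s$
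$$\int_{\mathcal C,\,|\zeta|\ge t_q}\|am(\delta_s\phi_j)m\chi D\|_1\,|d\zeta|\le C\beta_s\,m_r^2m_s^2(rs)^{-1/2}.\tag{5.12}$$
By (5.2), the $\nu$-integral of the right side is acceptable for (5.8).

### 5.4. Proof of (b)

We estimate $\operatorname{Tr}(\{\sigma\cdot a,\sigma\cdot\boldsymbol\pi\}mK_-m)$. For $r\ge2$ we split the observable into its orbital part $\{a,\boldsymbol\pi\}$ and its spin part $\sigma\cdot\operatorname{curl}a$.

**Small $\zeta$.** Consider the part $|\zeta|\le t_r$ of (5.11), tested against the orbital part. If $r=1$, take instead all of $\mathcal C$ and the whole observable.

For any $t\le t_1$, the part $|\zeta|\le t$ of the integral defines $t$ times a $t$-admissible function. Indeed, it scales with $t$, decays cubically, and near $0$ differs from $\lambda_-$ by a smooth function.

Replace $K$ by $K_0$. To estimate the contribution of $w_s$, apply (5.10) once to the whole part $|\zeta|\le t_q$, and apply (5.12) to the rest. If $r,s$ are not distant, then $t_q\asymp t_r$ and (5.10) suffices for the rest. The replacement therefore costs $O(\sum_s\beta_sm_r^2m_s^2(rs)^{-1/2})$.

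Functions of $K_0$ have symmetric scalar kernels, so the terms containing $p$ have zero trace. Only $-2a\cdot A$ remains. By the first bound in (5.9), applied to both $a$ and $A$, it contributes $O(\beta_rm_r^4/r)$. This settles $r=1$.

From now on $r\ge2$. Put $g(\lambda)=(1+r|\lambda|/m_r^2)^{-\operatorname{sgn}\lambda}$. For $b$ supported near $\Omega_r$, Lemma 3(a,b) and (2.3), with $k=r^{-1/2}$, give
$$\|b\,g(K)\|_{HS}\le Cr^{-3/4}\|b\|_{L^2},\qquad\|g(K)\,bD\,g(K)\|_{HS}\le Cr^{-5/4}\|b\|_{L^2}.\tag{5.13}$$

**The spin part.** Use (3.2) with $f=K_-$, and write $\operatorname{curl}a$ as a commutator with $p$. The divided difference of $\lambda_-$ is at most $(1_{x<0}+1_{y<0})g(x)g(y)$. By (5.13) and (5.5), the spin part is at most
$$C\|g(K)\,m^2(\operatorname{curl}a)\,g(K)\|_{HS}\,\|m^2B\,1(K<0)\|_{HS}\le C\sum_s\beta_sm_r^2m_s^2r^{-1/4}s^{-3/4}.$$
This is acceptable by (5.2).

**The orbital part for $|\zeta|\ge t_r$.** Treat one component $a=a_l$. Let $X$ be $x_l$ cut off outside a neighbourhood of $\Omega_r$, and put $Y=i[K,X]=\{m^2\nabla X,\boldsymbol\pi\}$. Then $m\{a,\pi_l\}m=\frac12\{a,Y\}$.

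Let $F$ be the value of $i[K,Y]$ at $A=0$, and write
$$i[K,Y]=F+F',\qquad[K,F]=G+G',\qquad G=[K_0,F].$$
By Leibniz's rule, these operators are finite sums of the following terms, with $\|b\|_{L^2}\le C\beta_r$ and $|c|\le C$:

| Operator | Terms |
|---|---|
| $F'$ | $m_r^4\,bD$, $\ m_r^4\,Db$ |
| $G$ | $m_r^6r^{-2}\,DcDD$ |
| $G'$ | $m_r^6r^{-1}$ times $bDD$, $\ DbD$ or $DDb$ |

Higher derivatives of $A$ are again written as commutators with $p$, and $\nabla(A^2)=2A\cdot\nabla A$ counts as $Db$.

Since $RYR=i[X,R]$ and $\{Y,R^2\}-2RYR=[[Y,R],R]$,
$$\{Y,R^2\}=2i[X,R]-iR[F',R]R-iR^2(G+G')R^2.\tag{5.14}$$
Differentiate in $\zeta$, multiply by $\zeta^3a$, take the trace and integrate over $|\zeta|\ge t_r$. The left side gives the quantity we want. The first term on the right has zero trace, because $a$ commutes with $X$. Three terms remain.

*The $F'$ term.* The matrix elements of $F'$ are multiplied by
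$$\int\zeta^3\,\partial_\zeta\frac{x-y}{(x-\zeta)^2(y-\zeta)^2}\,d\zeta.$$
Over all of $\mathcal C$, residues show that this has modulus $C\,1_{xy<0}\,|xy|/(x-y)^2$. For $|x|\le|y|$, the omitted part $|\zeta|\le t_r$ is $O((1+|x|/t_r)^{-2}(1+|y|/t_r)^{-1})$. Both are at most $Cg(x)g(y)(g(x)+g(y))$. By (5.13), the term is bounded by
$$C\|a\,g(K)\|_{HS}\,\|g(K)F'g(K)\|_{HS}\le C\beta_rm_r^4/r.$$

*The $G'$ term.* Put $t=|\zeta|$. Lemma 3(a) and (2.3) give
$$\|aR\|_{HS}\le Crk^{3/2}t^{-1},\qquad\|RG'R\|_{HS}\le C\beta_rm_r^6r^{-1}k^{7/2}t^{-2}.$$
So the integrand is $O(\beta_rm_r^6k^5t^{-2})$.

*The $G$ term.* Under transposition $R_0$ is symmetric and $G$ is antisymmetric, so $\operatorname{Tr}(aR_0^2GR_0^2)=0$. We may therefore subtract the corresponding expression for $K_0$.

The integrand consists of the terms $\zeta^{-2}\operatorname{Tr}(a\phi_i(K)G\phi_j(K))$ with $\{i,j\}=\{2,3\}$. Replace the two factors by their $K_0$ versions, one at a time. In each difference, put one $D$ of $G$ into (5.10) or its adjoint, and the other two on the remaining factor. The integrand is then bounded by $C(k/(r\Gamma))^2$ times the sum over $s$ of the left sides of (5.10).

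Distant $s$ are covered by (5.12) and (5.3). Each of the boundedly many other $s$ contributes $O(\beta_sm_r^6k^5t^{-2})$, like the $G'$ term. Finally,
$$\int_{\mathcal C,\,|\zeta|\ge t_r}m_r^6k^5t^{-2}\,|d\zeta|\le C(m_r^4/r+m_rm_1^3),$$
and the $\nu$-integral of the right side is $O(1)$. This proves (5.8), and with it Lemma 7. ∎

## 6. Proof of Theorem 2

We need a crude bound near a nucleus (compare [ES]). For every $A$,
$$\operatorname{Tr}\big(P_A-C|x|^{-1}1(|x|\le1)\big)_-\le C'(1+\|\nabla A\|^2).\tag{6.1}$$
To prove it, take $k\asymp1+\|\nabla A\|^2$ with $k\ge4$ and $A$ $k$-weak. Let $\chi$ equal $1$ on $|x|\le1/k$ and vanish for $|x|\ge2/k$. Since $\chi P_A\chi\le2P_A+2|\nabla\chi|^2$, the operator is bounded below by
$$\big[\tfrac12P_A-C\min(k,|x|^{-1})1(|x|\le1)\big]+k^{-1}\chi(P_A-Ck/|x|)\chi.$$
The first part contributes $O(k)$ by (1.2). So does the second, by (2.4) and (1.2) with $A=0$.

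Now let $C_1$ be large, and put
$$k_0=\min\big\{Z,\ C_1(\sqrt{Z/d}+\|\nabla A\|^2)\big\},\qquad\ell_i=\frac{\max(Z_i,k_0)}{2k_0^2}\le\frac d2.$$
Apply (2.1) with the following partition. At $y_i$ use a cutoff $\psi_i$ that equals $1$ for $|x-y_i|\le\ell_i/8$ and vanishes for $|x-y_i|\ge\ell_i/4$. Elsewhere use balls of radius $c\ell(x)$. There are boundedly many balls of each dyadic size. We show that the total error is $O(Zk_0+Z\|\nabla A\|^2)$.

*Outer balls.* By (V1) and (V2), Proposition 4 applies with $k^2=\min(k_0^2,Z/\ell)$. We have $k^2\ell\le Z$ and $\sum k^3\ell\le CZk_0$, as required.

*Nuclei with $Z_i<2k_0$.* Here $\ell_i\asymp1/k_0$, and $V+\Lambda\le Ck_0/|x-y_i|$ on the support of $\psi_i$. By (6.1) and scaling, the localized trace is $O(k_0^2+k_0\|\nabla A\|^2)$. The local Weyl term and $Z_i^2$ are $O(k_0^2)$.

*Nuclei with $Z_i\ge2k_0$.* In this case $k_0<Z$. Rescale lengths by $Z_i$ and put $L=Z_i\ell_i\ge2$. On $L/2\le|x|\le L$, cut off $A$ and interpolate $W_i$ to $-1/L$. By (V2), Hardy's inequality and the choice of $C_1$, the resulting model satisfies the hypotheses of §4. So do the models obtained by first adding a constant $O(L^{-2})$ to $W_i$.

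Apply (2.1) to these models, using $\psi_i$ and outer balls. Proposition 6 evaluates the total trace. Proposition 4, with $k^2=1/|x|$, evaluates the outer terms. Subtracting gives, for $|\lambda|\le CL^{-2}$,
$$\operatorname{Tr}(\psi_i(H-\lambda)\psi_i)_-=c_0\int\psi_i^2V_+^{5/2}-\tfrac14+O(L^{-1/2}).$$
In the original units the correction is $-Z_i^2/4$ and the error is $O(Z_ik_0)$. Adding all contributions proves Theorem 2. ∎

## 7. Proof of Theorem 1

### 7.1. The Thomas–Fermi potential

Put $\mathcal R=Z^{3/2}d^{-1/2}\ge Z^{5/3}$ and $\mathsf D(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}$. We recall the following facts [L1]. There is $\mu\ge0$, vanishing for $N\ge Z$, such that $V=V^{\rm nuc}-\rho^{\rm TF}*|x|^{-1}-\mu$ satisfies
$$\rho^{\rm TF}=\frac{V_+^{3/2}}{3\pi^2},\qquad\int\rho^{\rm TF}=\min(N,Z),\qquad\mathcal E_N^{\rm TF}=-c_0\int V_+^{5/2}-\mu N-\mathsf D(\rho^{\rm TF}).$$
Moreover $0\le V+\mu\le V^{\rm nuc}$, and $V\le Ck^2$ with $k(x)^2=\min(Z/\ell,\ell^{-4})$.

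It follows that $\int V_+^{5/2}\le CZ^{7/3}$ and $\rho^{\rm TF}*|x|^{-1}\le CZ^{4/3}$. Since $cZ\le\int\rho^{\rm TF}\le CZ^3\mu^{-3/2}$, also $\mu\le CZ^{4/3}$.

Away from the nuclei, $\Delta V=4\pi\rho^{\rm TF}$. Harnack's inequality for $Ck^2-V$ and Schauder estimates give the following alternative on the ball of radius $c\ell$ about any $x$:
$$|\nabla^jV|\le Ck^2\ell^{-j}\quad(0\le j\le3),\qquad\text{or}\qquad V\asymp V(x)\le-k^2.\tag{7.1}$$
In either case the rescaled $C^{1,1/2}$ norm of $\ell^2\rho^{\rm TF}$ is at most $C\min(Z/\ell,Z^{4/3})$. Schauder estimates for $V+\mu$ and for $W_i$ now give (V1) and (V2). For the fourth derivative, note that $V\asymp Z_i/\ell$ in the region concerned, so $\rho^{\rm TF}$ is as smooth as $V$ there.

Theorem 2 therefore applies to $\lambda V$, uniformly for $\frac12\le\lambda\le2$.

### 7.2. Lower bound

Choose the gauge $\operatorname{div}A=0$, so that $\|\nabla A\|=\|B\|$. Let a normalized state have one-body density matrix $\gamma$ and density $\rho$. The Lieb–Oxford inequality [LO] bounds its repulsion below by $\mathsf D(\rho)-C\int\rho^{4/3}$. So its energy, without the field term, is at least
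$$\operatorname{Tr}((P_A-V)\gamma)-\mu N-\mathsf D(\rho^{\rm TF})-C\int\rho^{4/3}.$$
Inequality (1.2) with $U=c\min(\rho^{2/3},Z^{2/3}\rho^{1/3})$, together with Young's inequality, gives
$$C\int\rho^{4/3}\le\delta\operatorname{Tr}(P_A\gamma)+C'(Z^{5/3}+\|B\|^2),\qquad\delta=C'Z^{-2/3}.$$
Write $(1-\delta)P_A-V=(1-2\delta)(P_A-V)+\delta(P_A-2V)$, and apply Theorem 2 to $V$ and $2V$. The energy is at least
$$\mathcal E_N^{\rm TF}+\tfrac14\sum Z_i^2-C\mathcal R-CZ\|B\|^2.$$
For small $\alpha Z$, the field energy absorbs the last term.

### 7.3. Upper bound

We take $A=0$. To control the Coulomb energy of the trial state we need the classical pointwise Weyl law. It follows from the same resolvent algebra as (5.14).

**Lemma 8.** Let $V\in L^2+L^\infty$ satisfy $|\nabla^jV|\le Ck^2\ell^{-j}$ for $0\le j\le3$ on $|x|\le\ell$, where $k\ell\ge c$. Then the density $\rho$ of $1(p^2-V<0)$ satisfies
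$$\big|\rho(0)-V(0)_+^{3/2}/(3\pi^2)\big|\le Ck^2/\ell.$$

*Proof.* Scale to $\ell=1$ and put $v=V(0)$. Adding a positive constant to $V$ increases $\rho$, so it suffices to treat $v\ge k^{4/3}$. Shrinking the ball to radius $cv/k^2$ and rescaling, we may assume $v\asymp k^2$. By Lemma 3(b) we may also assume $k\ge2$.

Ignore spin. Put $R=(H-z)^{-1}$ and $u=R\delta_0$, and let $G(z)$ be the value at $0$ of $u-1/(4\pi|x|)$. This is a Herglotz function whose measure $\varsigma$ is the spectral measure of $H$ at the point $0$, and $G'=R^2(0,0)$.

The function $w=\chi(x\cdot\nabla+1)u$ has $w(0)=G$ and solves $(H-z)w=Qu$, where
$$Q=\chi(2V+2z+x\cdot\nabla V)+[H,\chi](x\cdot\nabla+1).$$
Therefore
$$G=(RQR)(0,0)=2(v+z)G'-\tfrac12\big(R^2[H,[H,Q]]R^2\big)(0,0).$$
Let $|\operatorname{Re}z|\le Ck^2$, $\eta=\operatorname{Im}z\ge k$ and $q^2=k^2+\eta$. Lemma 3(c), summed over dyadic windows, gives $\|u\|^2\le Cq/\eta$. By Lemma 3(a), the last term above is $O(q^4\eta^{-2}\|u\|^2)=O(q^5\eta^{-3})$.

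The resolvent identity shows that $G/\sqrt z\to i/(4\pi)$ as $\eta\to\infty$. Integrate $(G/\sqrt{v+z})'$ along vertical rays on which $|v+z|\asymp q^2$. This gives
$$G=i\sqrt{v+z}/(4\pi)+O(q^3\eta^{-2}).$$

Let $C_0$ be large. Join $z_1=-C_0k^2+ik$ to $z_2=ik$ by going up to height $k^2$, across, and down. Pleijel's elementary inequality [P] states that
$$\Big|\varsigma((-C_0k^2,0))-\frac1\pi\operatorname{Im}\int_{z_1}^{z_2}G\,dz\Big|\le Ck\big(|G(z_1)|+|G(z_2)|\big).$$
Hence $\varsigma((-C_0k^2,0))=v^{3/2}/(6\pi^2)+O(k^2)$. The mass below $-C_0k^2$ is $O(1)$ by Lemma 3(b). Spin doubles the result. ∎

Return to the Thomas–Fermi potential, and let $\delta=C_2Z^{-1/3}$. Let $\chi$ equal $1$ for $\ell\le1$ and vanish for $\ell\ge2$. Put
$$\gamma_\pm=\chi\,1\big(p^2-(1\pm\delta)V<0\big)\,\chi.$$
Their densities satisfy
$$|\rho_\pm-(1\pm\delta)^{3/2}\rho^{\rm TF}|\le C\min(Z\ell^{-2},\ell^{-5}).\tag{7.2}$$
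For $1/Z\le\ell\le2$, this follows from (7.1) with Lemma 8 or Lemma 3(b). For $\ell\le1/Z$, it follows from $\rho_\pm\le CZ^3$, which holds because $p^2$ has norm $O(Z^2)$ on the negative spectral subspace. For $\ell\ge2$, it follows from $\rho^{\rm TF}\le C\ell^{-6}$.

The right side of (7.2) has $L^1$ norm $O(Z^{2/3})$ and $L^{6/5}$ norm $O(Z^{5/6})$. So for large $C_2$, some convex combination $\gamma$ of $\gamma_\pm$ has trace $\min(N,Z)$. By the Hardy–Littlewood–Sobolev inequality, $\mathsf D(\rho_\gamma-\rho^{\rm TF})\le CZ^{5/3}$.

Write $T(\lambda)=\operatorname{Tr}(p^2-\lambda V)_-$. Since $p^2-V=2(p^2-\lambda V)-(p^2-(2\lambda-1)V)$, Theorem 2 gives
$$\operatorname{Tr}((p^2-V)\gamma_\pm)\le T(1\pm2\delta)-2T(1\pm\delta)+C=-c_0\int V_+^{5/2}+\tfrac14\sum Z_i^2+O(\mathcal R).$$
Here the cutoff $\chi$ costs $O(1)$, by IMS and (1.2). The terms linear in $\delta$ cancel, and $\delta^2Z^{7/3}=O(Z^{5/3})$.

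Lieb's variational principle [L2] bounds the ground state energy by $\operatorname{Tr}((p^2-V^{\rm nuc})\gamma)+\mathsf D(\rho_\gamma)$ whenever $0\le\gamma\le1$ and $\operatorname{Tr}\gamma\le N$. Hence
$$E_N^*\le\operatorname{Tr}((p^2-V)\gamma)-\mu N-\mathsf D(\rho^{\rm TF})+\mathsf D(\rho_\gamma-\rho^{\rm TF})\le\mathcal E_N^{\rm TF}+\tfrac14\sum Z_i^2+C\mathcal R.$$
This completes the proof of Theorem 1. ∎
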